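# Smallest eigenvalue gaps and level repulsion for Gaussian potentials on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A generic Schrödinger operator on a closed manifold has simple spectrum, but this fact does not say how close two eigenvalues can be. We study the question for Gaussian potentials whose Fourier coefficients at frequency $r$ have standard deviation $e^{-w(r)}$, with $w$ concave. On every closed connected manifold, the gap above a large eigenvalue $\lambda$ is almost surely at least $e^{-w(2\sqrt\lambda)}$, up to a power of $\lambda$. For smooth classes with sublinear $w$, this logarithmic rate is attained on the round sphere of every dimension $d\ge2$. We also establish Wigner's repulsion law on every such manifold of dimension $d\ge 2$: for each $k\ge2$, the probability that the $k$th gap is below $\delta$ has exact order $\delta^2$. The upper bounds on gap probabilities come from a convexity inequality that needs neither rank-one perturbations nor control of the size of eigenvalue clusters.

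## 1 Introduction

A basic question about a typical Schrödinger operator is how close its consecutive eigenvalues can be. For real symmetric matrices, von Neumann and Wigner (1929) observe that a double eigenvalue imposes two conditions. This suggests that a gap smaller than $\delta$ has probability of order $\delta^2$. One line of research proves the qualitative part of this picture for elliptic operators. Albert (1975) and Uhlenbeck (1976) show that the spectrum is generically simple. Arnold (1972), Colin de Verdière (1988) and Greilhuber and Kepplinger (2023) study the codimension of multiplicities. Hillairet and Judge (2011, 2026) treat finite-dimensional families, and Morozov and Shelukhin (2026) treat finite symmetry groups. These results give no rate for the gaps. Another line of research is quantitative, but relies on one-dimensional or explicit spectra. On the circle, the small gap near $\lambda$ is governed by the Fourier coefficient of the potential at frequency $2\sqrt\lambda$ (Trubowitz (1977), Kappeler and Mityagin (2001), Pöschel (2011)). Blomer, Bourgain, Radziwiłł and Rudnick (2017) study the smallest gaps of rectangles by Diophantine methods. In the opposite direction, Boulard (2026) shows that a generic rough planar domain has arbitrarily small gaps.

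This paper gives a sharp quantitative form of generic simplicity on arbitrary closed manifolds. We take a Gaussian potential whose coefficients at frequency $r$ have size $e^{-w(r)}$. Our first result is that, almost surely,
$$
\limsup_{k\to\infty}\frac{-\log(\lambda_{k+1}-\lambda_k)}{w(2\sqrt{\lambda_k})}\le 1
$$
whenever $w(r)/\log r\to\infty$. Equality holds on the round sphere if also $w(r)/r\to0$. Hence the rate known on the circle is the worst possible rate in every dimension. For potentials of finite smoothness, we find the worst-case power of $\lambda$ only up to an additive constant that depends on the dimension. Our second result is the two-sided bound $\mathbb P(\lambda_{k+1}-\lambda_k<\delta)\asymp\delta^2$ for each fixed $k\ge2$. We are not aware of a published result of either kind on a general manifold.

The closest probabilistic work concerns random operators and matrices. The estimate of Minami (1996) uses perturbations of rank one. Aizenman, Peled, Schenker, Shamis and Sodin (2017) and Nguyen, Tao and Vu (2017) use independent noise in all matrix entries. A smooth random potential provides neither. For continuum alloy-type models at low energy, Dietlein and Elgart (2021) overcome the lack of rank-one structure, with bounds on small spacings that are weaker than any power of $\delta$.

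Our argument combines several known tools. We regularize the variational principle of Fan (1949) by a quadratic penalty, whose maximizer is the Fantope projection of Vu, Cho, Lei and Rohe (2013). We then use the divergence structure behind the Hessian measures of Trudinger and Wang (1997). The close pairs on the sphere are time-reversal doublets of the kind described by Shnirelman (see the addendum to Lazutkin (1993)). We locate them in the clusters of Weinstein (1977), and estimate their splitting by the method of Combes and Thomas (1973). The lower bound on the repulsion probability uses the sign change of Herzberg and Longuet-Higgins (1963).

Section 2 sets up the model. Section 3 states a general inequality for Gaussian families of operators and specializes it to potentials. Section 4 determines the rate of the smallest gaps, Section 5 proves the repulsion law, and Section 6 concludes. The general inequality is proved in the Appendix.

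## 2 A small gap problem

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$. Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with $-\Delta e_j=\mu_j^2e_j$ and $0=\mu_1<\mu_2\le\cdots$. We consider
$$
H=-\Delta+V,\qquad V=V_0+\sum_{j\ge1}e^{-w(\mu_j)}g_je_j, \tag{1}
$$
where $V_0$ is a fixed continuous real function and the $g_j$ are independent standard Gaussian variables. The eigenvalues of $H$ are $\lambda_1\le\lambda_2\le\cdots$, with real orthonormal eigenfunctions $\varphi_k$. The $k$th gap is $G_k=\lambda_{k+1}-\lambda_k$.

**Assumption 1.** *The function $w:[0,\infty)\to[0,\infty)$ is concave and nondecreasing, with $w(0)=0$. For some $s>d$, we have $w(r)\ge s\log(1+r)$ for all large $r$.*

Assumption 1 covers finite smoothness, $w(r)=s\log(1+r)$, as well as the Gevrey and analytic rates $w(r)=ar^\gamma$ with $0<\gamma\le1$. Concavity implies
$$
w(r+r')\le w(r)+w(r'),\qquad w(\theta r)\ge\theta w(r)\ \ (0\le\theta\le1),\qquad w(r)\le C(1+r). \tag{2}
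$$

Norms without a subscript are $L^2$ or operator norms. Unless stated otherwise, the positive constants $c,C$ depend only on $M$, $w$ and $V_0$. We use the Weyl bounds $\mu_{k+1}^d\asymp k$ and
$$
\sum_{\mu_j\le K}e_j(y)^2\le CK^d\qquad(y\in M,\ K\ge1). \tag{3}
$$
Since $s>d$, the series in (1) converges almost surely in a Sobolev space of order larger than $d/2$. Thus $V$ is continuous. Fernique's theorem and the min-max principle give
$$
\mathbb P(\|V\|_\infty>R)\le Ce^{-cR^2},\qquad |\lambda_k-\mu_k^2|\le\|V\|_\infty. \tag{4}
$$

## 3 Gap probabilities for Gaussian families

### 3.1 A general inequality via convexity

Let $H_0$ be a self-adjoint operator on an infinite-dimensional real Hilbert space, bounded below and with compact resolvent. Let $h\mapsto B(h)$ be a linear map from $\mathbb R^N$, $N\ge2$, to bounded symmetric operators, with $\|B(h)\|\le b|h|$. Put $H(x)=H_0+B(x)$.

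We call *$k$-plane* at $x$ any plane spanned by orthonormal eigenvectors of $H(x)$ for $\lambda_k(x)$ and $\lambda_{k+1}(x)$. Given such a plane, let $Th$ be the traceless part of the compression of $B(h)$ to it. The map $T$ takes values in a two-dimensional space, which we equip with the Hilbert–Schmidt norm. Its singular values $m_1\ge m_2$ measure how strongly the family splits the pair at first order.

**Theorem 1.** *Let $x$ be a standard Gaussian vector in $\mathbb R^N$, let $a,\delta>0$, and let $A\subset\{\lambda_{k+1}-\lambda_k<\delta\}$ be a Borel set.*

*(i) If every point of $A$ has a $k$-plane with $m_1^2+m_2^2\ge a$, then $\mathbb P(x\in A)\le \delta\,kb\sqrt N/a$.*

*(ii) If every point of $A$ has a $k$-plane with $m_1m_2\ge a$, then $\mathbb P(x\in A)\le \delta^2k^2b^2N/a^2$.*

The proof is in the Appendix. The hypotheses involve only the two eigenvectors under study. Any number of other eigenvalues may lie arbitrarily close to them.

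### 3.2 Application to potentials

Fix $K\ge\max(1,\mu_2)$. Let $N$ be the number of frequencies $\mu_j\le K$, let $\Pi_K$ be the projection onto the corresponding $e_j$, and put $\sigma=e^{-w(K)}$. Each of the first $N$ coefficients in (1) has variance at least $\sigma^2$. We may therefore realize $V$ as
$$
V=V'+B(x),\qquad B(x)=\sigma\sum_{j\le N}x_je_j, \tag{5}
$$
where $x$ is standard Gaussian and independent of $V'$. We apply Theorem 1 conditionally on $V'$. By (3), we can take
$$
b=C\sigma K^{d/2},\qquad N\le CK^d. \tag{6}
$$

Let $(u,v)$ be an orthonormal basis of a $k$-plane, and put $\psi=u+iv$. In this basis, $Th$ has diagonal entries $\pm\frac12\int B(h)(u^2-v^2)$ and off-diagonal entry $\int B(h)uv$. Moreover, every traceless symmetric $2\times 2$ matrix is purely off-diagonal in some orthonormal basis. It follows that
$$
m_1^2+m_2^2=\frac{\sigma^2}{2}\|\Pi_K(\psi^2)\|^2,\qquad m_2=\sqrt2\,\sigma\min_{(u,v)}\|\Pi_K(uv)\|, \tag{7}
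$$
where the minimum runs over the orthonormal bases of the plane.

## 4 The smallest gaps

### 4.1 A lower bound on every manifold

We first show that $\psi^2$ has a substantial part at frequencies up to about $2\sqrt{\lambda_k}$. Take $\psi=\varphi_k+i\varphi_{k+1}$, which is of class $C^1$ and belongs to $H^2(M)$. Integration by parts gives
$$
\int|\psi|^2|\nabla\psi|^2+\frac12\int\big|\nabla|\psi|^2\big|^2
=\operatorname{Re}\int|\psi|^2\bar\psi\,(-\Delta\psi)
\le(\lambda_{k+1}+\|V\|_\infty)\int|\psi|^4.
$$
Put $\kappa=\mu_{k+1}$ and suppose that $\|V\|_\infty\le\kappa/2$. By (4), the factor on the right is at most $\kappa^2+\kappa$. Since $|\nabla(\psi^2)|^2=4|\psi|^2|\nabla\psi|^2$, we obtain
$$
\|\nabla(\psi^2)\|^2\le4\kappa(\kappa+1)\|\psi^2\|^2.
$$
Now choose $K=2\kappa+2$. Then $\|(1-\Pi_K)\psi^2\|^2\le\frac{\kappa}{\kappa+1}\|\psi^2\|^2$. Also $\int|\psi|^2=2$, so that $\|\psi^2\|^2\ge4/\mathrm{vol}(M)$. Therefore
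$$
\|\Pi_K(\psi^2)\|^2\ge\frac{4}{(\kappa+1)\,\mathrm{vol}(M)}.
$$
By (7), Theorem 1(i) applies with $a=c\sigma^2/\kappa$. Using (2), (6) and $k\le C\kappa^d$, we get
$$
\mathbb P\big(G_k<\delta,\ \|V\|_\infty\le\kappa/2\big)\le C\,\delta\,\kappa^{2d+1}e^{w(2\kappa)}. \tag{8}
$$

With $\delta=\kappa^{-3d-3/2}e^{-w(2\kappa)}$, the right-hand side is $C\kappa^{-d-1/2}$, which is summable in $k$. The condition $\|V\|_\infty\le\kappa/2$ holds for all large $k$, so the Borel–Cantelli lemma gives $G_k\ge\kappa^{-3d-3/2}e^{-w(2\kappa)}$ eventually. Finally, if $G_k<1$ and $k$ is large, then $|\kappa-\sqrt{\lambda_k}|\le1$ by (4). Together with (2), this proves the following bound.

**Proposition 1.** *Under Assumption 1, almost surely,*
$$
\lambda_{k+1}-\lambda_k\ \ge\ \lambda_k^{-(3d+2)/2}\,e^{-w(2\sqrt{\lambda_k})}\qquad\text{for all large }k.
$$

No property of the geodesic flow is used, and $-\Delta+V_0$ may have large multiplicities.

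### 4.2 Doublets on the round sphere

We now take $M=S^d$ and $V_0=0$, and show that the rate in Proposition 1 is attained.

**Assumption 2.** *We have $w(r)/r\to0$, and $\theta\in(0,1)$ satisfies $\sum_\ell\ell^de^{-(1-\theta)w(\ell)}<\infty$.*

Put $\nu_\ell=\ell(\ell+d-1)$, and let $\mathcal P_\ell$ be the projection onto the spherical harmonics of degree $\ell$. We work with complex functions and fix $\eta\in(0,1)$. In this subsection, constants may also depend on $\theta$, $\eta$ and the realization of $V$.

*i) The maximizing great circle*

Let $\bar V(\gamma)$ be the average of $V$ over an unoriented great circle $\gamma$. This is a continuous Gaussian process on a compact metric space. Its increments between distinct circles have positive variance, because all coefficients in (1) do. By Lemma 2.6 of Kim and Pollard (1990), such a process almost surely has a unique maximizer $\gamma_*$. Put $v_*=\bar V(\gamma_*)$.

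Choose coordinates in which $\gamma_*$ lies in the $(y_1,y_2)$-plane, and let $J=-i(y_1\partial_2-y_2\partial_1)$. This operator has integer spectrum, commutes with $\Delta$, and changes sign under complex conjugation. Write $V=\sum_{j\in\mathbb Z}V^{[j]}$ with $JV^{[j]}=jV^{[j]}$.

Only degrees $\ell\ge|j|$ contribute to $V^{[j]}$, and taking a $J$-component does not increase the sup norm. Hence
$$
\sum_je^{\theta w(|j|)}\|V^{[j]}\|_\infty\le\sum_\ell(2\ell+1)e^{\theta w(\ell)}\|\mathcal P_\ell V\|_\infty<\infty\quad\text{almost surely}. \tag{9}
$$
Indeed, the harmonics of degree $\ell$ form a space of dimension $O(\ell^{d-1})$. So the expectation of $\|\mathcal P_\ell V\|_\infty$ is $O(\ell^{d-1}e^{-w(\ell)})$, and Assumption 2 applies.

*ii) The top of a cluster*

Put $n=(1-\eta)\ell$. Let $P_\pm$ be the projections onto the harmonics of degree $\ell$ with $\pm J\ge n$, and let $P_0=\mathcal P_\ell-P_+-P_-$.

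Every sequence of normalized harmonics $f_\ell$ has a subsequence with a semiclassical measure. This is a probability measure on the unit cosphere bundle, invariant under the geodesic flow (Zworski (2012), Chapters 5 and 15). Along the subsequence, $\langle f_\ell,Vf_\ell\rangle$ tends to the integral of $\bar V$ against this measure, which is at most $v_*$.

If $f_\ell$ is in the range of $P_0$, the measure is supported where the symbol of $J$ has modulus at most $1-\eta$. This compact set excludes $\gamma_*$, on which the symbol equals $\pm1$. By uniqueness of the maximizer, there is $c_0>0$ such that
$$
P_0VP_0\le(v_*-3c_0)P_0\qquad\text{for large }\ell. \tag{10}
$$

The normalized harmonics proportional to $(y_1+iy_2)^\ell$ concentrate uniformly on $\gamma_*$. Thus the largest eigenvalue of $\mathcal P_\ell V\mathcal P_\ell$ on degree $\ell$ tends to $v_*$. If $f$ is a corresponding unit eigenvector, then $f-(-\Delta-\nu_\ell)^{-1}(1-\mathcal P_\ell)Vf$ is an approximate eigenfunction of $H$ with error $O(1/\ell)$. Hence $H$ has an eigenvalue $E=\nu_\ell+v_*+o(1)$.

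Put $P=P_++P_-$ and $Q=1-P$. Consider $D=Q(H-E)Q$ on the range of $Q$. Its block on the range of $P_0$ is at most $-2c_0$, by (10). Its block on the other degrees has an inverse of norm $O(1/\ell)$. The off-diagonal blocks are bounded by $\|V\|_\infty$. Block inversion gives $\|D^{-1}\|\le1/c_0$ for large $\ell$. The Schur complement
$$
S=P(H-E)P-PVQD^{-1}QVP
$$
acts on the range of $P$ and commutes with complex conjugation. It has a nonzero kernel, because $E$ is an eigenvalue of $H$.

*iii) Coupling between the two directions of travel*

For $\varepsilon>0$, the function $w_\varepsilon(r)=\min\{\theta w(r),\varepsilon r\}$ is concave, nondecreasing and subadditive. Define
$$
\Phi(m)=w_\varepsilon\big(\min\{(n-m)_+,2n\}\big),
$$
so that $|\Phi(m)-\Phi(m')|\le w_\varepsilon(|m-m'|)$. Multiplication by $V^{[j]}$ shifts $J$ by $j$. Therefore
$$
\big\|e^{\Phi(J)}Ve^{-\Phi(J)}-V\big\|\le\sum_j\big(e^{w_\varepsilon(|j|)}-1\big)\|V^{[j]}\|_\infty.
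$$
By (9) and dominated convergence, we can fix $\varepsilon$, independently of $\ell$, so that the right-hand side is at most $c_0/2$. Since $e^{\Phi(J)}$ commutes with $\Delta$ and $Q$, we get $\|e^{\Phi(J)}D^{-1}e^{-\Phi(J)}\|\le2/c_0$.

Now $\Phi(J)$ vanishes on the range of $P_+$ and equals $w_\varepsilon(2n)$ on the range of $P_-$. For large $\ell$, we have $w_\varepsilon(2n)=\theta w(2n)$, because $w$ is sublinear. Conjugating each factor in $P_-SP_+=P_-(V-VQD^{-1}QV)P_+$, we find
$$
\beta:=\|P_-SP_+\|\le Ce^{-\theta w(2n)}. \tag{11}
$$

Take a nonzero $f_++f_-$ in the kernel of $S$, with $f_\pm$ in the range of $P_\pm$. After a complex conjugation if needed, $\|f_+\|\ge\|f_-\|$. Since $P_+Sf_+=-P_+Sf_-$, we have $\|Sf_+\|\le2\beta\|f_+\|$. The same bound holds for $\bar f_+$, which is orthogonal to $f_+$. Thus $\|Sf\|\le3\beta\|f\|$ for all $f$ in the span of $f_+$ and $\bar f_+$.

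For such $f$, the function $\Psi=f-D^{-1}QVf$ satisfies $(H-E)\Psi=Sf$ and $\|\Psi\|\ge\|f\|$. These functions form a two-dimensional space, so $H$ has at least two eigenvalues in $[E-3\beta,E+3\beta]$. Combining this with (11) gives the upper bound on the gaps.

**Proposition 2.** *Let $M=S^d$, $V_0=0$ and $\eta\in(0,1)$. Under Assumptions 1 and 2, almost surely, for every large $\ell$ there is an index $k$ such that*
$$
\lambda_k=\ell(\ell+d-1)+O(1),\qquad \lambda_{k+1}-\lambda_k\le Ce^{-\theta w(2(1-\eta)\ell)}.
$$

### 4.3 The sharp rate

If $w(r)/\log r\to\infty$, every $\theta<1$ satisfies the summability condition in Assumption 2. We let $\theta\to1$ and $\eta\to0$ along sequences and use (2). If $w(r)=s\log(1+r)$, the condition reads $\theta s<s-d-1$. Propositions 1 and 2 then combine as follows.

**Corollary 1.** *Under Assumption 1, the following statements hold almost surely.*

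*(i) If $w(r)/\log r\to\infty$, then on every $M$ and for every $V_0$,*
$$
\limsup_{k\to\infty}\frac{-\log(\lambda_{k+1}-\lambda_k)}{w(2\sqrt{\lambda_k})}\le1.
$$
*If also $w(r)/r\to0$, equality holds for $M=S^d$ and $V_0=0$.*

*(ii) If $w(r)=s\log(1+r)$, then*
$$
\limsup_{k\to\infty}\frac{-\log(\lambda_{k+1}-\lambda_k)}{\log\sqrt{\lambda_k}}\le s+3d+2.
$$
*For $M=S^d$, $V_0=0$ and $s>d+1$, this upper limit is at least $s-d-1$.*

For example, take $w(r)=ar^\gamma$ with $0<\gamma<1$. On the sphere, the upper limit of $\lambda_k^{-\gamma/2}\log(1/G_k)$ is exactly $2^\gamma a$. Both parameters of the Gevrey class can thus be read from the smallest gaps of one realization.

## 5 Level repulsion

We return to a general $M$ and $V_0$. In this section $k$ is fixed, and constants outside Section 5.1 may depend on it.

### 5.1 Products of nearly degenerate eigenfunctions

To use Theorem 1(ii), we need a lower bound on $m_2$. By (7), we must show that two orthogonal functions in a $k$-plane cannot have almost disjoint supports.

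We use the doubling inequality of Bakri (2013). There are $r_0,C>0$, depending only on $M$, such that every complex solution of $\Delta f=Wf$ on $M$ with $W\in L^\infty$ satisfies
$$
\|f\|_{L^2(B_{2r}(y))}\le e^{C(1+\|W\|_\infty^{2/3})}\|f\|_{L^2(B_r(y))}\qquad(y\in M,\ r\le r_0). \tag{12}
$$
We also use two standard elliptic estimates. If $|\Delta f|\le2\Lambda|f|$ with $\Lambda$ large, then
$$
\|f\|_\infty\le C\Lambda^{d/4}\|f\|,\qquad |\nabla f(y)|\le\frac Cr\sup_{B_r(y)}|f|\quad(r\le\Lambda^{-1/2}). \tag{13}
$$

**Lemma 1.** *There are $C_*$ and $\Lambda_*$, depending only on $M$, with the following property. For $\Lambda\ge\Lambda_*$, put $L=\Lambda^{2/3}\log\Lambda$ and $K=C_*\Lambda^{1/2}L^2$. If $\|V-\lambda_k\|_\infty\le\Lambda$ and $G_k\le e^{-C_*L}$, then every orthonormal basis $(u,v)$ of a $k$-plane satisfies $\|\Pi_K(uv)\|\ge e^{-C_*L}$.*

*Proof.* Put $\varepsilon=e^{-C_*L}$. The constants $C_1,C_2,\dots$ below do not depend on $C_*$, which is chosen last.

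The operator $H-\lambda_k$ preserves the plane and has norm at most $\varepsilon$ on it. Consequently, both functions
$$
Z=u+i\varepsilon v,\qquad Y=v+i\varepsilon u
$$
satisfy $|\Delta f|\le(\Lambda+4)|f|$. Thus (12) and (13) apply to them. Applying (13) to the two eigenfunctions also gives $|u|,|v|\le C\Lambda^{d/4}$, so the imaginary parts of $Z$ and $Y$ are at most $C\varepsilon\Lambda^{d/4}$.

Let $y_0$ maximize $|Z|$, so that $|Z(y_0)|\ge\mathrm{vol}(M)^{-1/2}$. By (13), we have $|Z|\ge|Z(y_0)|/2$ on $B_r(y_0)$, with $r=c\Lambda^{-1/2}$. Hence $|u|\ge c$ on this ball.

Apply (12) a number of times of order $\log\Lambda$, first to increase the radius and then along chains of balls of fixed size. This shows that $|Y|\ge e^{-C_1L}$ somewhere in $B_{r/4}(y_0)$. Put $\tau=C_2L/r$, and let $y_1$ maximize $|Y(y)|e^{-\tau\,\mathrm{dist}(y,y_0)}$. The maximum is at least $e^{-(C_1+C_2/4)L}$. Outside $B_{r/2}(y_0)$, the same function is at most $C\Lambda^{d/4}e^{-C_2L/2}$. For large $C_2$, we conclude that
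$$
y_1\in B_{r/2}(y_0),\qquad |Y(y_1)|\ge e^{-C_3L},\qquad |Y|\le e\,|Y(y_1)|\ \text{ on }B_{1/\tau}(y_1).
$$
By (13), we have $|Y|\ge|Y(y_1)|/2$ on $B_{r_1}(y_1)\subset B_r(y_0)$, with $r_1=c/\tau$. If $C_*$ is large, the imaginary part of $Y$ is negligible there. The product $f=uv$ therefore satisfies $|f|\ge e^{-C_4L}$ on $B_{r_1}(y_1)$, and has constant sign on this ball.

The heat kernel at time $t$, centered at $y_1$, has mass at most $Ce^{-cr_1^2/t}$ outside the ball. Since $\|f\|_\infty\le C\Lambda^{d/2}$, the choice $t=r_1^2/(C_5L)$ with large $C_5$ gives
$$
\tfrac12e^{-C_4L}\le|e^{t\Delta}f(y_1)|\le Ct^{-d/4}\|e^{t\Delta/2}f\|
\le Ct^{-d/4}\big(\|\Pi_Kf\|+e^{-tK^2/2}\|f\|\big).
$$
Here $t\asymp\Lambda^{-1}L^{-3}$, so $tK^2\ge cC_*^2L$. For large $C_*$, the last term can be absorbed in the left-hand side, and the claim follows. $\square$

### 5.2 The upper bound

Let $\Lambda_0\ge\max(\Lambda_*,3\mu_{k+1}^2)$ be large. For $\Lambda=2^i\Lambda_0$, $i\ge0$, take $L$ and $K$ from Lemma 1 and put
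$$
A_\Lambda=\{G_k<\delta,\ \|V\|_\infty\le\Lambda/3\}.
$$
On this event, $\|V-\lambda_k\|_\infty\le\Lambda$ by (4). The event $\{G_k<\delta\}$ is covered by $A_{\Lambda_0}$ and the events $A_\Lambda\cap\{\|V\|_\infty>\Lambda/6\}$, $i\ge1$.

Suppose first that $\delta\le e^{-C_*L}$. On $A_\Lambda$, Lemma 1 and (7) give $m_1m_2\ge2\sigma^2e^{-2C_*L}$. Since $w(K)\le CK$ and $L\le K$, Theorem 1(ii) yields
$$
\mathbb P(A_\Lambda\mid V')\le\delta^2e^{CK}. \tag{14}
$$
The same bound holds if $x$ is replaced by $\sqrt2\,x$ in (5).

We next account for the rarity of large potentials. If $\|V\|_\infty>\Lambda/6$, then either $\|V'\|_\infty>\Lambda/12$ or $|x|\ge\rho:=\Lambda/(12b)$.

The first event has probability at most $Ce^{-c\Lambda^2}$. This follows from (4), because $V'$ is the average of $V'+B(x)$ and $V'-B(x)$, which both have the law of $V$.

For the second event, note that on $\{|x|\ge\rho\}$ the density of $x$ is at most $2^{N/2}e^{-\rho^2/4}$ times the density of $\sqrt2\,x$. By (6) and $s>d$, we have $\rho^2\ge c\Lambda^2K^d$ and $N\le CK^d$. So this factor is at most $e^{-c\Lambda^2}$ when $\Lambda_0$ is large.

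Combining both cases with (14), we obtain
$$
\mathbb P\big(A_\Lambda\cap\{\|V\|_\infty>\Lambda/6\}\big)\le C\delta^2e^{CK-c\Lambda^2}. \tag{15}
$$

If instead $\delta>e^{-C_*L}$, then $1\le\delta^2e^{2C_*L}$. In that case (14) is trivial and (15) follows from (4).

Since $K=C_*\Lambda^{11/6}(\log\Lambda)^2=o(\Lambda^2)$, the bounds (15) are summable over $i$. Adding (14) for $\Lambda=\Lambda_0$, we conclude that
$$
\mathbb P(G_k<\delta)\le C\delta^2. \tag{16}
$$

### 5.3 The lower bound

Let $k\ge2$. We construct a loop of potentials that forces a degeneracy.

Fix a smooth, compactly supported radial function $\zeta\ge0$ on $\mathbb R^d$ such that $-\Delta-\zeta$ has negative spectrum. Its lowest eigenvalue $E_0<0$ is simple and isolated, with a positive radial eigenfunction. Since $d\ge2$, there are continuous paths $y_1(t),\dots,y_k(t)$ in $M$, $0\le t\le1$, that never meet, exchange the first two points, and return the others to their starting positions. Put
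$$
U_t(y)=-\varepsilon^{-2}\sum_{i\le k}\zeta\big(\mathrm{dist}(y,y_i(t))/\varepsilon\big),
$$
so that $U_1=U_0$.

Consider $-\Delta+V_0+U_t$ as $\varepsilon\to0$. Rescaling around each point and using the IMS localization formula gives, uniformly in $t$,
$$
\varepsilon^2\lambda_i\to E_0\quad(i\le k),\qquad \liminf\varepsilon^2\lambda_{k+1}>E_0.
$$
Moreover, the $k$ rescaled and cut-off ground states are orthonormal, with Rayleigh quotients $\varepsilon^{-2}(E_0+o(1))$. They therefore lie at distance $o(1)$ from the span of the first $k$ eigenfunctions. For small fixed $\varepsilon$, their projections form a basis of that span which depends continuously on $t$. At $t=1$, this basis returns with two vectors exchanged. Thus $G_k>0$ along the loop, and the real bundle of the first $k$ eigenfunctions over the loop is not orientable.

Both properties persist under perturbations of the loop that are small in the sup norm. We may therefore replace it by a Lipschitz loop in the span of finitely many functions $e_1,\dots,e_p$. Extend that loop to a Lipschitz family $U_z$ in the same span, indexed by the closed unit disc $\mathbb D$.

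Put $X=V-V_0$, and choose $r>0$ so small that both properties persist when $\|X\|_\infty\le r$. On this event, which has positive probability, the gap $G_k(V+U_z)$ vanishes for some $z\in\mathbb D$. Otherwise the bundle would extend over the disc and be orientable. The gap is Lipschitz in $z$, with a deterministic constant. For $\delta\le1$, it is thus smaller than $\delta$ on a subset of $\mathbb D$ of area at least $c\delta^2$. By Fubini's theorem,
$$
c\delta^2\,\mathbb P(\|X\|_\infty\le r)\le\int_{\mathbb D}\mathbb P\big(G_k(V+U_z)<\delta,\ \|X\|_\infty\le r\big)\,dz\le C\,\mathbb P(G_k<\delta).
$$
For the last inequality, adding $U_z$ shifts only the first $p$ Gaussian coordinates. These coordinates and their shifts are bounded on the event considered, so the ratio of the two densities is bounded uniformly in $z$. With (16), we arrive at the repulsion law.

**Proposition 3.** *Under Assumption 1, for every $k\ge2$ there are constants $0<c_k\le C_k<\infty$ such that*
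$$
c_k\,\delta^2\le\mathbb P(\lambda_{k+1}-\lambda_k<\delta)\le C_k\,\delta^2\qquad(0<\delta\le1).
$$
*The upper bound also holds for $k=1$.*

The exponent is that of the Gaussian Orthogonal Ensemble, whatever the geometry of $M$ and the smoothness class of the noise. In particular, for $k\ge2$ and $q>0$, the moment $\mathbb E[G_k^{-q}]$ is finite if and only if $q<2$.

## 6 Concluding remarks

For Gaussian potentials on a closed manifold, the smallest gaps near energy $\lambda$ are bounded below by the size of the Fourier coefficients at frequency $2\sqrt\lambda$, up to a power of $\lambda$. The round sphere shows that this logarithmic rate is optimal in every dimension $d\ge2$, for smooth classes with sublinear $w$. At each fixed index $k\ge 2$, small gaps have the probability predicted by the codimension count of von Neumann and Wigner.

Three points are not settled here. For finite smoothness, Corollary 1(ii) leaves an additive constant in the exponent undetermined. For linear $w$, Proposition 1 applies, but we do not prove that its rate is attained. Finally, our constant $C_k$ in Proposition 3 grows faster than any power of $k$, so the proposition does not describe the statistics at the scale of the mean spacing.

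## Appendix: Proof of Theorem 1

We construct a convex Lipschitz function whose Hessian is large on $A$, and then bound the Gaussian averages of its Hessian.

Let $\mathcal C$ be the set of symmetric finite-rank operators $\Gamma$, with range in the domain of $H_0$, such that $0\le\Gamma\le1$ and $\operatorname{Tr}\Gamma=k$. Define
$$
F(x)=\sup_{\Gamma\in\mathcal C}\Big\{-\operatorname{Tr}[H(x)\Gamma]-\frac\delta2\operatorname{Tr}[\Gamma^2]\Big\}. \tag{A.1}
$$
This is a finite supremum of affine functions of $x$, each with Lipschitz constant at most $kb$. Hence $F$ is convex and $kb$-Lipschitz.

Fix $x\in A$, and take an orthonormal eigenbasis $(\varphi_j)$ of $H(x)$ in which $\varphi_k,\varphi_{k+1}$ span the given $k$-plane. Put
$$
n_j=\min\{1,(\xi-\lambda_j)_+/\delta\},
$$
where $\xi$ is chosen, by continuity, so that $\sum_jn_j=k$. Then $\Gamma_x=\sum_jn_j\,\varphi_j\otimes\varphi_j$ belongs to $\mathcal C$.

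The operator $\Xi=H(x)+\delta\Gamma_x-\xi$ is diagonal in this basis. Its $j$th entry is nonpositive if $n_j=1$, zero if $0<n_j<1$, and nonnegative if $n_j=0$. Therefore $\operatorname{Tr}[\Xi(\Gamma-\Gamma_x)]\ge0$ for all $\Gamma\in\mathcal C$. The expression in braces in (A.1) equals its value at $\Gamma_x$ minus
$$
\operatorname{Tr}[\Xi(\Gamma-\Gamma_x)]+\frac\delta2\operatorname{Tr}[(\Gamma-\Gamma_x)^2]. \tag{A.2}
$$
Thus $\Gamma_x$ attains the supremum.

The sequence $(n_j)$ is nonincreasing, lies in $[0,1]$ and has sum $k$. So $n_k=1$ if and only if $n_{k+1}=0$. These two equalities would imply $\lambda_{k+1}-\lambda_k\ge\delta$, which is excluded on $A$. Hence $0<n_{k+1}\le n_k<1$.

It follows that $\Xi$ vanishes on the $k$-plane, and that $\Gamma_x-Th/\delta$ belongs to $\mathcal C$ for small $h$. Here $Th$ is extended by zero on the orthogonal complement of the plane. Insert this operator in (A.1) at the point $x+h$. Using (A.2) and $\operatorname{Tr}[B(h)\,Th]=\|Th\|_{HS}^2$, we get
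$$
F(x+h)\ge F(x)-\operatorname{Tr}[B(h)\Gamma_x]+\frac1{2\delta}\|Th\|_{HS}^2. \tag{A.3}
$$

By Alexandrov's theorem, a convex function has a second-order Taylor expansion at almost every point. Its Hessian is also the almost-everywhere limit of the Hessians of its mollifications (Evans and Gariepy (1992), Section 6.4). At almost every point of $A$, (A.3) gives $\nabla^2F\ge T^*T/\delta$. Let $\mathsf e_2$ denote the second elementary symmetric function of the eigenvalues of a matrix. Since eigenvalues are monotone in the matrix order, we obtain
$$
\operatorname{Tr}\nabla^2F\ge\frac{m_1^2+m_2^2}{\delta},\qquad \mathsf e_2(\nabla^2F)\ge\frac{m_1^2m_2^2}{\delta^2}\qquad\text{almost everywhere on }A. \tag{A.4}
$$

Now let $f$ be a mollification of $F$. It is smooth, convex and $kb$-Lipschitz, and its derivatives of positive order are bounded. Gaussian integration by parts gives
$$
\mathbb E[\Delta f]=\mathbb E[x\cdot\nabla f]\le kb\sqrt N, \tag{A.5}
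$$
and similarly
$$
\mathbb E\big[|x|\Delta f\big]=\mathbb E\big[(|x|x-x/|x|)\cdot\nabla f\big]\le kb(N+1).
$$
Next, $2\,\mathsf e_2(\nabla^2f)$ is the divergence of $(\Delta f\,I-\nabla^2f)\nabla f$. By convexity, $0\le\Delta f\,I-\nabla^2f\le\Delta f\,I$. One more integration by parts yields
$$
2\,\mathbb E[\mathsf e_2(\nabla^2f)]=\mathbb E\big[x\cdot(\Delta f\,I-\nabla^2f)\nabla f\big]\le kb\,\mathbb E\big[|x|\Delta f\big]\le2k^2b^2N. \tag{A.6}
$$

The integrands on the left of (A.5) and (A.6) are nonnegative, so Fatou's lemma transfers both bounds to $F$. Combining them with (A.4) and Markov's inequality proves (i) and (ii). $\square$
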